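\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,a4wide}
\usepackage{hyperref}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\B{\mathbb{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Asphericity of smooth projective surfaces is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective surface, given by equations with algebraic
coefficients. We prove that no algorithm decides whether $X$ is aspherical, and that the
aspherical surfaces cannot even be recursively enumerated. The same holds in every higher
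dimension. The proof encodes a finite $2$-complex in a configuration of totally geodesic
curves on an arithmetic ball quotient, and analyses the homotopy type of a cyclic cover
branched along this configuration.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety. It is called \emph{aspherical} if its
universal cover is contractible. A curve is aspherical exactly when its genus is positive.
For surfaces, several sufficient conditions are known. One is to be a smooth fibration with
aspherical base and fibre. Another is to carry a nonpositively curved metric. This applies
to the branched covers of Mostow--Siu~\cite{MS}, Zheng~\cite{ZHENG} and
Stover--Toledo~\cite{ST}, and, as Panov~\cite{PANOV} showed, to some of Hirzebruch's covers
of the plane branched along lines~\cite{HIRZ}. There are also obstructions, the simplest
being a rational curve.

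In topology no general test can exist. Collins and Miller~\cite{CM} proved that asphericity
of finite $2$-complexes is undecidable, and Davis's reflection trick~\cite{DAVIS} carries
this over to closed manifolds. The manifolds so obtained need not be algebraic, and the
fundamental groups of smooth projective varieties obey strong restrictions~\cite{ABCKT}.
Arbitrary finitely presented groups do occur if mild singularities are allowed, by a theorem
of Kapovich~\cite{KAP}. Smooth surfaces with exotic fundamental groups have recently been
constructed by Hu and Wu~\cite{HW}. Neither result concerns the recognition of asphericity.

Our subject is therefore the following question: \emph{can one decide, from its equations,
whether a smooth projective variety is aspherical?} As far as we know, it was open in every
dimension greater than one. We show that the answer is negative in each of these dimensions;
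see Theorem~\ref{thm:main}. In fact the set of aspherical varieties is not recursively
enumerable, so no list of effectively verifiable sufficient conditions can account for all
aspherical surfaces.

The main step is Theorem~\ref{thm:surface}, which attaches a smooth projective surface $X$
to any finite connected $2$-complex $K$. If $X$ is aspherical then so is $K$, and if all
subcomplexes of $K$ are aspherical then so is $X$. The difficulty is that the second
assertion requires control of the whole homotopy type of $X$, and not merely of a subgroup
of $\pi_1(X)$.

In Section~\ref{sec:polygons} we replace each triangle of $K$ by a plane polygon. In
Section~\ref{sec:lines} we turn the sides of these polygons into complex lines in a ball,
meeting only in triple points, and show that the resulting orbifold is aspherical exactly
when $K$ is. In Section~\ref{sec:arithmetic} we make this arrangement periodic under an
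arithmetic lattice. The linear relations between concurrent lines have unit coefficients,
which prevents double points from appearing. The periodic orbifold is then a tree of pieces,
each governed by a subcomplex of $K$. Section~\ref{sec:undecidable} deals with effectivity
and concludes.

Besides~\cite{CM}, we depend on the theorem of Stover and Toledo that branched covers along
totally geodesic divisors exist virtually. Blowing up multiple points before branching is
Hirzebruch's construction. Our computation with meridians follows Randell's method for real
line arrangements~\cite{RANDELL}, and the congruence argument in Lemma~\ref{lem:rigid} is of
a kind going back to Millson~\cite{MILLSON}.

\section{Definitions and preliminaries}
\label{sec:prelim}

We collect here three tools: the orbifold attached to a weighted arrangement, a curvature
criterion for asphericity, and the theorem of Stover and Toledo. Throughout, $p\geq 5$ is a
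prime, and paths are composed from left to right.

\subsection{Weighted arrangements}

Let $U\subseteq\C^2$ be open and convex. A \emph{weighted arrangement} in $U$ is a locally
finite set of complex lines, each with a nonzero weight in $\Z/p$, such that a point of $U$
lying on two lines lies on exactly three, whose weights sum to zero. Blow up these triple
points. Let $Z(U)$ be the cyclic cover of degree $p$ of the blow-up which is branched along
the strict transforms of the lines, with monodromy given by the weights. It is smooth,
because the strict transforms are disjoint and the exceptional curves have trivial
monodromy. Put
\[
O(U)=Z(U)\times_{\Z/p}E(\Z/p).
\]
For an open subset $U'\subseteq U$ we write $O(U')$ for the part lying over $U'$. Up to
homotopy $Z(U)$ is a cover of $O(U)$, classified by a homomorphism
$\chi:\pi_1O(U)\to\Z/p$. So one of these spaces is aspherical if and only if the other is.

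By attaching a \emph{$p$-cone} along a loop we mean gluing in the mapping cylinder of the
standard map $S^1\to B(\Z/p)$. Each line meets $U$ in a convex set. Hence $O(U)$ is obtained,
up to homotopy, from the complement of the strict transforms in the blow-up by attaching a
$p$-cone along one meridian of each line.

\begin{lemma}\label{lem:convex}
Suppose that the arrangement is finite. Let $U'\subseteq U$ be a nonempty convex open set
which meets every line and contains every triple point of $U$. Then $O(U')\to O(U)$ is a
homotopy equivalence, and so is the inclusion of the complements of the strict transforms.
\end{lemma}

\begin{proof}
Take a locally finite cover of $U$ by small balls whose closures meet only lines through
their centres. To each ball assign a point of $U'$ lying on all the lines through its
centre, using only finitely many points in total. A partition of unity turns this assignment
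into a smooth map $\pi:U\to U'$. The vector field $\pi(q)-q$ is tangent to the lines and
radial near the triple points, so its flow lifts to the blow-up and to $Z(U)$. The forward
flow preserves $U'$. It attracts every compact set to the convex hull of the chosen points,
and so moves it into $U'$.
\end{proof}

In particular, if $U$ meets just one line, then $O(U)\simeq B(\Z/p)$ and $\chi$ is an
isomorphism.

\subsection{A curvature criterion}

Let $S$ be a connected complex built from disjoint connected complexes $S_v$ by attaching
finitely many new edges, and then finitely many $2$-cells. Assume that the boundary of each
new cell is a cyclic sequence of new edges separated by paths in the $S_v$, which we call
\emph{corners}. The link at $v$ is the graph with a vertex for each end of a new edge in
$S_v$ and an edge for each corner in $S_v$. It maps to $S_v$. Its pullback to the universal
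cover of $S_v$ is the \emph{developed link}. The following is a geometric form of the weight
test for relative presentations~\cite{BP}.

\begin{lemma}\label{lem:curvature}
Suppose that the new cells are given the shapes of convex Euclidean polygons, with compatible
side lengths, so that every embedded cycle in every developed link has total angle at least
$2\pi$. Then $S$ is aspherical if and only if all the $S_v$ are.
\end{lemma}

\begin{proof}
Collapsing each $S_v$ to a point gives a nonpositively curved complex of groups with vertex
groups $\pi_1(S_v)$. By~\cite[Theorem III.$\mathcal{C}$.4.17]{BH} it is developable, and its
universal development $\Delta$ is CAT(0). Thus the components of the preimage of $S_v$ in
the universal cover $\widetilde S$ are universal covers of $S_v$, and collapsing all these
components gives the contractible complex $\Delta$. For $n\geq2$, the group
$H_n(\widetilde S)$ is therefore the direct sum of their homology groups in degree $n$.
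\end{proof}

\subsection{Ball quotients}

Let $F$ be a CM field with maximal real subfield different from $\Q$. Consider a Hermitian
form on $F^3$ which has signature $(2,1)$ at one archimedean place and is definite at the
others. A torsion-free congruence subgroup $\Gamma$ of its unitary group acts freely and
cocompactly on the complex hyperbolic plane $\B$, and $Y=\B/\Gamma$ is a smooth projective
surface.

\begin{theorem}\label{thm:ST}
\textup{(See \cite[Theorem 1.2 and Section 2]{ST}.)} Let $D$ be an integral combination of
totally geodesic curves on $Y$. There is a finite unramified cover of $Y$ on which the
cohomology class of $D$ becomes divisible by $p$.
\end{theorem}

We normalize the metric of $\B$ to have sectional curvatures in $[-4,-1]$. If a geodesic
triangle $axb$ has angle at least $\pi/2$ at $x$, comparison with the hyperbolic plane gives
\begin{equation}\label{eq:obtuse}
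d(a,b)\geq d(a,x)+d(x,b)-1.
\end{equation}

\section{Polygons attached to a $2$-complex}
\label{sec:polygons}

From now on $K$ is a finite connected simplicial complex of dimension $2$. After barycentric
subdivision, its vertices are coloured by $\Z/3$ so that adjacent vertices have different
colours. An edge has \emph{type $i$} if it joins the colours $i$ and $i+1$, and we orient it
in this direction. In this section we associate a plane polygon with each triangle of $K$.

\subsection{Exponents}

List the integers from $0$ to $31$ in the order
\begin{equation}\label{eq:list}
1,3,\dots,31,\ 30,28,\dots,0,
\end{equation}
and cut the list into four \emph{blocks} of eight terms. Let $\kappa_k$ take the values
$1,2,3,4,-4,-3,-2,-1$ as $k$ runs through a block. We say that edges of type $0$ \emph{own}
the first block, edges of type $1$ the second, and edges of type $2$ the last two.

Let the prime $p$ exceed the number of edges by more than $64$. Choose distinct elements
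$m(\alpha)\in\F_p$, one for each edge $\alpha$, and put
\[
e_k(\alpha)=\tfrac1{16}+\kappa_k\,m(\alpha)\in\F_p\qquad\text{if $\alpha$ owns $k$.}
\]
For a triangle $T$, let $e_k(T)$ be $e_k(\alpha)$ for the side $\alpha$ of $T$ which owns
$k$. The $e_k(T)$ sum to $1$ over each half of~\eqref{eq:list}. We require that all
$e_k(\alpha)$ be nonzero, and that in each half the first fifteen partial sums of the
$e_k(T)$ avoid $\{-1,0,1,2\}$. The eighth partial sum is $\frac12$, and each of the other
fourteen is a nonconstant affine function of a single $m(\alpha)$. So at most $64$ values are
forbidden for each $m(\alpha)$, and the requirements can be met.

\subsection{The polygons}

Let $\varphi=(1+\sqrt5)/2$, and let $\epsilon$ be a power of $\varphi$ with
$15p\epsilon<1/10$. We work in the real plane with coordinates $(x,t)$, and call $t$ the
\emph{height}. The line $x=k$ is \emph{column} $k$, and the region between columns $k$ and
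$k+1$ is \emph{strip} $k$. Every segment below joins two consecutive columns.

Fix a triangle $T$ and write $e_k=e_k(T)$. Put $n_0=n_{31}=0$, and define integers
$n_1,\dots,n_{30}\in[2,p-3]$ by
\[
n_{2j-1}\equiv e_1+e_3+\dots+e_{2j-1}-1\pmod p,\qquad n_{2j}=p-1-n_{2j-1}\qquad(1\leq j\leq15).
\]
The \emph{upper path} starts at $(0,0)$ and goes through the strips $0,\dots,30$ in order. In
strip $k$ it has $2n_k+1$ segments, travelled alternately to the right and to the left. The
rightward segments have slope $0$ and the leftward ones have slope $\epsilon$, except that
the last five segments of the whole path have slopes
\[
0,\quad\varphi,\quad-1,\quad\varphi^{-1},\quad-1.
\]
The path ends at $(31,-h)$, where $h=\varphi^3+(15p-17)\epsilon$ is independent of $T$.

To obtain the \emph{lower path}, make the same construction with $(e_{30},e_{28},\dots,e_0)$
in place of $(e_1,e_3,\dots,e_{31})$, and apply the half-turn which exchanges $(0,0)$ and
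$(31,-h)$. The upper path followed by the lower path is an oriented closed polygon $P_T$. We
translate these polygons vertically by distinct multiples of $10$.

We do not count the initial point of a path among its vertices. The upper path then has
$1+n_{k-1}+n_k$ vertices on column $k\geq1$. This number is $p$ if $k$ is even, and is
congruent to $e_k$ if $k$ is odd. By symmetry, the lower path has $p$ vertices on each odd
column $k<31$, and a number congruent to $e_k$ on each even column $k$.

A vertex is a \emph{pass} if its two segments lie in different strips, and a \emph{turn}
otherwise. Its \emph{second} segment is the left one in the case of a pass, and the higher
one in the case of a turn. The other segment is its \emph{first}.

\begin{lemma}\label{lem:polygons}
The polygons $P_T$ are simple and pairwise disjoint, and have the following properties.
\begin{enumerate}
\item At a pass the two slopes are equal. At a turn they differ by a power of $\varphi$.
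\item The polygon arrives at each vertex of the upper path along the second segment, and at
each vertex of the lower path along the first.
\item Suppose that a segment of slope $s$ in strip $k$ and a segment of slope $s'$ in strip
$k-1$ meet column $k$ at heights $t$ and $t'$. If $\tau=t-t'$ is nonzero, then
$\tau(s+s'-\tau)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the upper path, each leftward segment has larger slope than its two neighbours. So the
successive vertices on any column have decreasing heights, and the path is simple. Outside
strip $30$ its heights lie in $(-\frac1{10},0]$. In strip $0$ the lower path, read backwards,
begins
\[
(0,0),\ (1,-1),\ (0,-\varphi),\ (1,-\varphi^2),\ (0,-\varphi^3),\ (1,-\varphi^3),
\]
and after this its heights lie in $(-\varphi^3-\frac1{10},-\varphi^3]$. Together with the
half-turn symmetry of the construction, this gives simplicity, disjointness and (2). The
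differences of slopes at turns are $\epsilon$, $1$, $\varphi$ and $\varphi^2$, which gives
(1).

For (3) we must see that $\tau$ is not in the closed interval with ends $0$ and $s+s'$. For
segments of different polygons, $|\tau|>5>2\varphi\geq|s+s'|$. Consider one polygon, and
suppose first that both slopes are in $\{0,\epsilon\}$. If the segments lie on the same path,
then $\tau<0\leq s+s'$. Otherwise $|\tau|>4$.

By symmetry, the only remaining case is $k=1$, with $s\in\{0,\epsilon\}$ and $(t',s')$ one of
\[
(-1,-1),\quad(-1,\varphi^{-1}),\quad(-\varphi^2,-1),\quad(-\varphi^2,\varphi).
\]
If the right-hand segment is on the lower path, then $\tau\leq-\varphi<-1\leq s+s'$. If it is
on the upper path, then $\tau>-t'-\frac1{10}$, which is positive and exceeds $s'+\epsilon$ in
all four cases.
\end{proof}

\subsection{Counting vertices}

For a set $I$ of vertices of $P_T$, let $v(I)\in\F_p^{32}$ record the number of its elements
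on each column. For the set of all vertices we get $e(T)=(e_k(T))_k$. Let
$E\subset\F_p^{32}$ be the subspace of vectors whose restriction to the $j$th block has the
form $k\mapsto c+c_j\kappa_k$, with $c$ independent of $j$. It contains every $e(T)$.

\begin{lemma}\label{lem:count}
If $I$ is a nonempty proper set of consecutive vertices of $P_T$, then $v(I)\notin E$.
\end{lemma}

\begin{proof}
We first show that $v(I)\neq0$. Each of the columns $0$ and $31$ carries fewer than $p$
vertices, so we may assume that $I$ avoids these columns. Then $I$ lies on one path, say the
upper one. Let $k$ be the leftmost column that it meets. As $I$ contains no vertex on column
$k-1$, it has at most $n_k+1<p$ vertices on column $k$. Hence $v(I)\neq0$.

Now suppose that $v(I)\in E$. Two segments separate $I$ from its complement, and their
endpoints lie on at most two odd and two even columns. On any other column $k$, the vertices
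of each path are either all in $I$ or all outside it, so $v(I)_k\in\{0,e_k(T)\}$. In each
block, $v(I)$ therefore agrees with one of the vectors $0$ and $e(T)$ in at least three
places. Being affine in $\kappa_k$, it agrees with that vector on the whole block. The
constant $c$ is $0$ in the first case and $\frac1{16}$ in the second, so the same case occurs
in all four blocks. Thus $v(I)=0$ or $v(I)=e(T)$. This contradicts the first paragraph,
applied to $I$ or to its complement.
\end{proof}

\section{An arrangement in the ball}
\label{sec:lines}

We now realize the polygons by complex lines, and determine which subarrangements have
aspherical orbifolds. Multiply all heights by $\varphi^{-2}$. Lemma~\ref{lem:polygons}
remains true, and every slope now satisfies $|s|\leq\varphi^{-1}$. Let $F=\Q(\sqrt5,i)$, with
ring of integers $\cO$.

\subsection{The lines}

Use coordinates $(z,w)$ on $\C^2$, with $z=x+iy$, and call $2\im w-|z|^2$ the \emph{depth}
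of a point. To column $k$, for $0\leq k\leq 31$, we assign the \emph{vertical} $z=k$, with
equation $z-k$ and weight $-2$. To a segment $\sigma$ in strip $k$, of slope $s$ and with
left endpoint $(k,t)$, we assign the \emph{rail} $w=f_\sigma(z)$, where
\[
f_\sigma(z)=t+s(z-k)+\tfrac i2\big((2k+1)z-k(k+1)\big).
\]
It has equation $w-f_\sigma(z)$ and weight $1$. Let $\cC$ be the set of verticals and rails.

A vertex $(k,t)$ of a polygon gives a point $(k,t+ik^2/2)$ of depth zero, lying on one
vertical and two rails. We call it a \emph{junction}. If $\sigma$ and $\sigma'$ are the two
segments at this vertex, Lemma~\ref{lem:polygons}(1) shows that
\begin{equation}\label{eq:unit}
f_\sigma(z)-f_{\sigma'}(z)=\lambda\,(z-k)\quad\text{with }\lambda\in\cO^\times.
\end{equation}
Indeed, $\lambda=\pm i$ at a pass, and $\pm\lambda$ is a power of $\varphi$ at a turn.

\begin{lemma}\label{lem:depth}
Every intersection point of two lines of $\cC$ which is not a junction has negative depth.
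\end{lemma}

\begin{proof}
Along the rail of a segment of slope $s$ in strip $k$, the depth is
\begin{equation}\label{eq:depth}
(x-k)(k+1-x)+y(2s-y).
\end{equation}
This is negative for real $z\notin[k,k+1]$, which settles the intersections with verticals.
It also settles two rails of the same strip, since these can meet only over the real point
where the extended segments cross.

The set where~\eqref{eq:depth} is nonnegative is a disc of radius less than $1$, centred on
$x=k+\frac12$. So two rails whose strips are neither equal nor adjacent can meet only at
negative depth.

For adjacent strips, use the notation of Lemma~\ref{lem:polygons}(3). The difference of the
two functions is $\tau+(s-s'+i)(z-k)$. At its zero, \eqref{eq:depth} equals
\[
\frac{\tau(s+s'-\tau)}{1+(s-s')^2},
\]
which is negative unless $\tau=0$, that is, unless the point is a junction.
\end{proof}

Choose positive $\delta,\mu\in\Q(\sqrt5)$ and put
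\[
\B=\{(z,w)\in\C^2;\ |z|^2+\mu|w|^2<2\im w+\delta\}.
\]
We take $\delta$ so small that the points in Lemma~\ref{lem:depth} have depth less than
$-\delta$, and then $\mu$ so small that $\B$ contains all the junctions. By weak approximation
we can also arrange that the Galois conjugates satisfy $\mu'>0$ and $\mu'\delta'<-1$. The
bounded ellipsoid $\B$ is then the complex hyperbolic plane of the Hermitian form
\[
|z|^2+\mu|w|^2-2\im(w\bar u)-\delta|u|^2
\]
on $F^3$. This form is positive definite at the other archimedean place. The set $\cC$ is a
weighted arrangement in $\B$, and no two of its lines meet on $\partial\B$.

Call a subset $\cC'\subseteq\cC$ \emph{closed} if, whenever it contains two lines through a
junction, it contains the third. It is then a weighted arrangement too, and we write
$O_{\cC'}$ for its space $O(\B)$.

\subsection{A presentation}

\begin{proposition}\label{prop:presentation}
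Let $\cC'$ be closed. Consider the presentation with a generator $a_k$ for each vertical of
$\cC'$, a generator $b_\sigma$ for each rail of $\cC'$, and a relator
$a_kb_{\sigma}b_{\sigma'}$ for each junction whose three lines are in $\cC'$. Here $k$ is the
column of the corresponding vertex, $\sigma$ is its first segment and $\sigma'$ its second.
Then $O_{\cC'}$ is homotopy equivalent to the complex of this presentation with a $p$-cone
attached along each generator.
\end{proposition}

\begin{proof}
It suffices to identify the complement of the strict transforms with the presentation
complex, in such a way that the generators are meridians. Fix a small $\nu>0$ and then a much
smaller $\theta>0$. By two applications of Lemma~\ref{lem:convex}, we may replace $\B$ by the
convex set $\Omega$ of points with depth greater than $-\theta$ and $|y|<\theta$.

Cut $\Omega$ along the real hyperplanes $x=k\pm\nu$. Cut each slab $|x-k|<\nu$ further along
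hyperplanes $\re w=\mathrm{const}$, one between each two consecutive junctions on the
vertical $z=k$. These last hyperplanes meet no rail in the slab. All the pieces are convex,
and those in the slabs, which we call boxes, contain one junction each. As base point we use
the convex set where $y>0$ and $\im w$ is large. It meets every piece and every interface,
and misses all the lines.

Let $a_k$ be the positive loop around $z=k$ at large $\im w$. For $\sigma$ in strip $k$, take
a fibre $z=\mathrm{const}$ with $k+\nu\leq x\leq k+1-\nu$. Let $b_\sigma$ descend in this
fibre along a line $\re w=\mathrm{const}$, circle the rail positively, and return. Over this
range of $z$, the only lines present are the rails of strip $k$, and they have pairwise
distinct values of $\re w$. So $b_\sigma$ is well defined. Moreover, in each piece between
two slabs, and in each interface, the complement is a wedge of circles on the meridians of
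the lines present.

A box meets zero, one or three lines of $\cC'$, and only the last case needs discussion. By
Lemma~\ref{lem:convex} we may replace the box by $\C^2$ with these three lines. The
complement of their strict transforms is a line bundle over a thrice-punctured sphere. Its
fundamental group is generated by the three meridians, subject to the vanishing of the
meridian of the exceptional curve. That meridian is the product of $a_k$ with a large
positive circle in a nearby fibre. The large circle is the product of the two rail meridians,
the one with smaller $\re w$ coming first.

At a turn, this product is $b_\sigma b_{\sigma'}$ by the definition of first and second. At a
pass, $\sigma$ is the right-hand segment and $f_\sigma-f_{\sigma'}=i(z-k)$. Move the fibre
along the upper half of the circle $|z-k|=\nu$. Over the open semicircle, the rail of
$\sigma$ has the smaller $\re w$. At each end, the rail whose meridian is defined there has
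the larger $\im w$, so its descending path is unobstructed. The product is again
$b_\sigma b_{\sigma'}$. Thus the box contributes the complex of
$\langle a_k,b_\sigma,b_{\sigma'}\mid a_kb_\sigma b_{\sigma'}\rangle$.

Now glue the boxes of each slab together, and then glue the slabs and the intermediate
pieces from left to right. Each gluing is a homotopy pushout along the wedge of the meridians
common to both sides, and the result is the stated complex.
\end{proof}

\subsection{Asphericity of the local orbifolds}

For a closed set $\cC'$, let $K(\cC')$ be the union of the $1$-skeleton of $K$ and of those
triangles $T$ for which all the rails of $P_T$ are in $\cC'$. In particular $K(\cC)=K$.

\begin{proposition}\label{prop:local}
The space $O_{\cC'}$ is aspherical if and only if $K(\cC')$ is aspherical.
\end{proposition}

\begin{proof}
\emph{Step 1: eliminating the rails.} The verticals of $\cC'$, with their cones, form a
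classifying space $B\Phi$ for a free product $\Phi$ of groups of order $p$. Put $\xi_k=a_k$
for $k$ odd and $\xi_k=a_k^{-1}$ for $k$ even. Put $\eta_\sigma=b_\sigma$ if the oriented
segment $\sigma$ ends on an odd column, and $\eta_\sigma=b_\sigma^{-1}$ otherwise. By
Lemma~\ref{lem:polygons}(2), the relation at a vertex on column $k$ expresses the outgoing
generator in terms of the incoming generator $\eta$ as follows:
\[
\begin{array}{l|cc}
 & k\text{ odd} & k\text{ even}\\ \hline
\text{upper path} & \eta\,\xi_k & \xi_k\,\eta\\
\text{lower path} & \xi_k\,\eta & \eta\,\xi_k
\end{array}
\]
The rails of $P_T$ lying in $\cC'$ fall into maximal runs of consecutive rails. Along a run
with initial generator $\eta$, cancel the other generators against the relators. The $j$th
generator becomes $L_j\eta R_j$ with $L_j,R_j\in\Phi$, so its cone is attached along the
conjugate loop $\eta g_j$, where $g_j=R_jL_j$.

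If the run is all of $P_T$, then $\cC'$ contains all the verticals. We start the run with the
first segment of the upper path. One relator $L\eta R\eta^{-1}$ is left over. On either path,
all the vertices on one column precede all the vertices on the next column of the same parity.
So $L$ is a product of powers $\xi_k^p$ and is trivial in $\Phi$, while $R$ is
\[
R_T=\xi_1^{e_1}\xi_3^{e_3}\cdots\xi_{31}^{e_{31}}\,\xi_{30}^{e_{30}}\cdots\xi_2^{e_2}\xi_0^{e_0},
\qquad e_k=e_k(T).
\]
Let $Q$ be $B\Phi$ with a $2$-cell attached along $R_T$ for each triangle $T$ of $K(\cC')$.
We have shown that $O_{\cC'}$ is obtained from $Q$, up to homotopy, by attaching one loop
$\eta$ for each run and $p$-cones along the loops $\eta g_j$.

\emph{Step 2: $O_{\cC'}$ is aspherical if and only if $Q$ is.} Sending $\xi_k$ to the $k$th
basis vector defines a homomorphism $\pi_1(Q)\to\F_p^{32}/E$. For $j<j'$ in one run, it maps
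$g_j^{-1}g_{j'}$ to the class of $v(I)$, where $I$ is the set of vertices between the two
rails. By Lemma~\ref{lem:count}, the $g_j$ of a run are distinct in $\pi_1(Q)$.

Model each cone by a copy of $B(\Z/p)$, an edge joining it to $Q$, and a triangle with two
sides on this edge and one on $\eta$. Give the triangle a right angle at $B(\Z/p)$ and two
angles $\pi/4$ at $Q$. The developed link at $B(\Z/p)$ is a cycle of angle $p\pi/2$. The
developed link at $Q$ is a subdivision of a bipartite graph whose edges have angle $\pi/2$.
This graph has no double edges, because the $g_j$ of each run are distinct. So
Lemma~\ref{lem:curvature} applies.

\emph{Step 3: $Q$ is aspherical if and only if $K(\cC')$ is.} If $K(\cC')$ has no triangle,
both are aspherical. Otherwise all the verticals are present. Take the disjoint union of
$K(\cC')$ with one extra coloured triangle $T_0$, and put $e_k(\alpha)=0$ for the sides
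$\alpha$ of $T_0$. Identify all the vertices of colour $i$ to a single vertex $v_i$, for each
$i$. The result $K^*$ is homotopy equivalent to a wedge of $K(\cC')$ and circles.

For each $i$, join $v_i$ to $v_{i+1}$ by a chain of new edges which passes in order through
copies of $B\langle\xi_k\rangle$, one for each $k$ owned by the edges of type $i$. For each
edge $\alpha$ of $K^*$ of type $i$, attach a $2$-cell. Its boundary follows this chain, runs
through $\xi_k^{e_k(\alpha)}$ at the $k$th copy, and returns along $\alpha$. Call the
resulting complex $S$.

Cancel each edge $\alpha$ against its cell. What remains is a circle carrying the $32$ spaces
$B\langle\xi_k\rangle$, together with one cell for each triangle. The cell of $T_0$ fills in
the circle, and the other cells are then attached along the $R_T$. Hence $S\simeq Q$.

Finally, apply Lemma~\ref{lem:curvature} to $S$, with the subcomplexes $K^*$ and
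$B\langle\xi_k\rangle$. The new cells have $9$ or $17$ sides, and we make them regular, so all
angles exceed $\pi/2$. The developed links are bipartite, so we need only exclude double
edges. At $B\langle\xi_k\rangle$ there are none, because the exponents $e_k(\alpha)$ are
distinct. At $K^*$ there are none, because distinct edges of the same type are not homotopic
relative to their endpoints. Indeed, $H_1(K^*,\{v_0,v_1,v_2\})$ is the first homology of
$K(\cC')\sqcup T_0$ relative to its vertices, and distinct edges have distinct boundaries
there.
\end{proof}

\section{Arithmetic arrangements and projective surfaces}
\label{sec:arithmetic}

In this section we enlarge $\cC$ to an arrangement which is invariant under a cocompact
lattice, and show that its orbifold is assembled from the spaces $O_{\cC'}$.

Choose $r_0$ such that every line of $\cC$ and every junction lies within hyperbolic distance
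$r_0$ of every junction. Then choose $r>4r_0+4$ with the following property:
\begin{equation}\label{eq:far}
\text{a metric ball at distance at least $r/2$ from a junction meets at most one line of $\cC$.}
\end{equation}
This is possible for the following reason. A convex set far from a given point has small
visual diameter from that point, so it lies in a small Euclidean neighbourhood of a point of
$\partial\B$. And the lines of $\cC$ are disjoint on $\partial\B$.

\subsection{Congruence classes of lines}

Let $V\cong F^3$ be the space of affine functions of $(z,w)$ with coefficients in $F$,
endowed with the dual Hermitian form $\langle\ ,\ \rangle$. This form is definite at the
second place, hence anisotropic over $F$. A vector $u$ with $\langle u,u\rangle>0$ defines a
complex line $H_u$ in $\B$, and we have
\begin{equation}\label{eq:cosh}
|\langle u,u'\rangle|^2\leq\langle u,u\rangle\langle u',u'\rangle\cosh^2d(H_u,H_{u'}).
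\end{equation}

Let $\ell_1,\dots,\ell_n\in V$ be the chosen equations of the lines of $\cC$, and let
$\Lambda$ be an $\cO$-lattice containing them. Rescale the form by a positive integer so that
it is integral on $\Lambda$. For an integer $N\geq3$, put
\[
\Lambda_i=\{u\in\ell_i+N\Lambda;\ \langle u,u\rangle=\langle\ell_i,\ell_i\rangle\},\qquad
\cL=\{H_u;\ u\in\Lambda_1\cup\dots\cup\Lambda_n\}.
\]
The set $\cL$ contains $\cC$. It is invariant under the principal congruence subgroup
$\Gamma$ of level $N$ in the unitary group of $\Lambda$, which is torsion-free. It is locally
finite, since the vectors of the lines meeting a given compact set are bounded at both
archimedean places.

\begin{lemma}\label{lem:rigid}
For $N$ large enough, the following statements hold.
\begin{enumerate}
\item Each line of $\cL$ comes from a unique index $i$. Any family of lines of $\cL$ at
mutual distances at most $10r$ has distinct indices, and some isometry of $\B$ maps each of
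its members to the line of $\cC$ with the same index.
\item Giving each line the weight of its index makes $\cL$ a weighted arrangement.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in\Lambda_i$ and $u'\in\Lambda_j$ satisfy $d(H_u,H_{u'})\leq10r$. The difference
$\langle u,u'\rangle-\langle\ell_i,\ell_j\rangle$ lies in $N\cO$. It is bounded independently
of $N$, at the first place by~\eqref{eq:cosh} and at the second by the Cauchy--Schwarz
inequality. So it vanishes for $N$ large. If $i=j$, then $u-u'$ is isotropic, and $u=u'$.

A family as in (1) thus has the same Gram matrix as the corresponding $\ell_i$. By anisotropy
the two families satisfy the same linear relations. In particular, different indices give
different lines. Witt's theorem provides the isometry.

If $H_u$ and $H_{u'}$ are distinct and meet in $\B$, then by (1) the lines $\ell_i=0$ and
$\ell_j=0$ meet at a junction. By~\eqref{eq:unit}, the third line through this junction has
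equation $\ell_k=c\ell_i+c'\ell_j$ with $c,c'\in\cO$. Hence $cu+c'u'$ belongs to $\Lambda_k$,
and defines a third line through $H_u\cap H_{u'}$. By (1) there is no fourth. The three
weights are $1,1,-2$.
\end{proof}

\begin{remark}
This is the only place where we use that $\lambda$ in~\eqref{eq:unit} is a unit, and it is the
reason for the golden ratio in Section~\ref{sec:polygons}. With other slopes $\cL$ could have
double points, which would add commutation relations to Proposition~\ref{prop:presentation}.
\end{remark}

\subsection{A tree of local orbifolds}

Fix such an $N$. The notation $O(U)$ now refers to the arrangement $\cL$. By
Lemma~\ref{lem:rigid}, two triple points at distance at most $10r$ are at distance at most
$r_0$. So we can choose triple points $o_0,o_1,\dots$, at mutual distances greater than $10r$,
such that every triple point is within $r_0$ of one of them. We take $o_0$ to be a junction of
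$\cC$. Let $W_j$ be the open ball of radius $r$ about $o_j$. Metric balls are ellipsoids in
$\C^2$, hence convex.

An isometry carries the lines meeting $\overline{W_j}$ to a subset $\cC_j$ of $\cC$, and
carries $o_j$ to a junction. These lines and their intersection points are therefore within
$r_0$ of $o_j$. It follows that $\cC_j$ is closed, that $\cC_0=\cC$, and, by
Lemma~\ref{lem:convex}, that
\begin{equation}\label{eq:piece}
O(W_j)\simeq O_{\cC_j}.
\end{equation}

\begin{proposition}\label{prop:global}
The space $O(\B)$ is aspherical if and only if all the spaces $O_{\cC_j}$ are aspherical.
\end{proposition}

\begin{proof}
Put $\psi=d(o_0,\cdot)$, $B_\rho=\{\psi<\rho\}$ and $\rho_j=\psi(o_j)-r/2$. We exhaust $\B$
by the open sets
\[
U(\rho)=B_\rho\cup\bigcup_{\rho_j<\rho}W_j\qquad(\rho\geq r),
\]
beginning with $U(r)=W_0$. Suppose that $\rho<\rho'$ and that no $\rho_j$ lies strictly
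between them. We pass from $U(\rho)$ to $U(\rho')$ in two steps.

First we add the balls $W_j$ with $\rho_j=\rho$. Such a ball meets $U(\rho)$ in the convex set
$W_j\cap B_\rho$. Since $B_\rho$ is at distance $r/2$ from $o_j$, this set meets at most one
line, by~\eqref{eq:far}. So $O(W_j)$ is glued along a contractible space or along $B(\Z/p)$.
In the second case the group $\Z/p$ injects on both sides, as one sees by applying $\chi$.

Next we enlarge $B_\rho$ to $B_{\rho'}$. Call the point of a line nearest to $o_0$ its
\emph{foot}. Let $G$ be the complement of $\bigcup_{\rho_j\leq\rho}W_j$ in
$\{\rho\leq\psi\leq\rho'\}$. It is compact and contains no triple point. For $x\in G$, let $q$
be the foot of the line through $x$, or $q=o_0$ if $x$ lies on no line. Unless $q=x$, the
direction from $x$ to $q$ decreases $\psi$ and is tangent to the line in question.

We claim that if $x\in G\cap\partial W_j$ with $\rho_j\leq\rho$, then $q\neq x$ and this
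direction points into $W_j$. If not, \eqref{eq:obtuse} gives $d(q,o_j)\geq d(q,x)+r-1$. We
also have
\[
\psi(o_j)\geq\psi(q)+d(q,o_j)-2r_0-1.
\]
This is clear if $q=o_0$. Otherwise it follows from~\eqref{eq:obtuse} at the right angle $q$,
because the line passes within $r_0$ of $o_j$. Adding the two inequalities, we find
$\psi(o_j)\geq\psi(x)+r-2r_0-2>\rho+r/2$. This contradicts $\rho_j\leq\rho$.

By a partition of unity, there is thus a vector field near $G$ which is tangent to the lines,
points into these $W_j$, and decreases $\psi$ except at the feet. Its flow lifts to $Z(\B)$,
so the homotopy type changes only at the feet lying in $G$. Near a foot there are smooth
coordinates $(u,v)\in\C^2$ in which the line is $u=0$ and $\psi=\mathrm{const}+\re u+|v|^2$.
In the cover $u=\tilde u^p$, crossing the critical level joins $p$ contractible pieces by a
star. The effect on $O$ is to add a wedge summand $B(\Z/p)$.

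Thus $O(\B)$ is a tree of spaces. The vertex spaces are the $O(W_j)$ and copies of $B(\Z/p)$,
and the edge spaces are aspherical and $\pi_1$-injective. In the universal cover the edge
spaces are contractible, so the homology in degrees at least $2$ is the direct sum of that of
the vertex spaces. The result follows from~\eqref{eq:piece}.
\end{proof}

\subsection{The surface}

\begin{theorem}\label{thm:surface}
Let $K$ be a finite connected simplicial complex of dimension $2$, coloured as in
Section~\ref{sec:polygons}. There is a smooth projective surface $X$, which is a cyclic
branched cover of a blown-up compact ball quotient, with the following properties.
\begin{enumerate}
\item If $X$ is aspherical, then $K$ is aspherical.
\item If every subcomplex of $K$ containing the $1$-skeleton is aspherical, then $X$ is
aspherical.
\end{enumerate}
\end{theorem}

\begin{proof}
The lines of $\cL$ project to finitely many totally geodesic curves on $\B/\Gamma$. Let $D$ be
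their sum, with coefficient $1$ for the curves coming from rails and $p-2$ for those coming
from verticals. By Theorem~\ref{thm:ST}, the class of $D$ is divisible by $p$ on a finite
unramified cover $Y'$.

Blow up the triple points of $D$ on $Y'$. At each of them $D$ has multiplicity $p$, so the
class of the strict transform $\widehat D$ is still divisible by $p$. Hence there is a normal
cyclic cover $X$ of degree $p$ of the blow-up, branched along $\widehat D$ with monodromy
given by the weights. It is projective and connected. It is smooth because the components of
$\widehat D$ are smooth and disjoint.

The pullback of $X$ to $\B$ is $Z(\B)$, which is therefore a covering space of $X$. By
Propositions~\ref{prop:global} and~\ref{prop:local}, the surface $X$ is aspherical if and only
if all the complexes $K(\cC_j)$ are. They contain the $1$-skeleton of $K$, and $K(\cC_0)=K$.
\end{proof}

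\begin{remark}
The curves contracted by $X\to Y'$ have genus $(p-1)/2\geq2$. So $X$ never contains a rational
or elliptic curve, whether or not it is aspherical.
\end{remark}

\section{Undecidability}
\label{sec:undecidable}

It remains to check that the construction is effective, and to supply suitable complexes $K$.
In this section, a variety over $\overline{\Q}$ is given by homogeneous equations whose
coefficients are algebraic numbers in $\C$.

\begin{lemma}\label{lem:effective}
There is an algorithm which, given $K$, produces a smooth projective surface over
$\overline{\Q}$ homotopy equivalent to a surface $X$ as in Theorem~\ref{thm:surface}.
\end{lemma}

\begin{proof}
We use the decidability of real closed fields and the effective triangulation of compact
semialgebraic sets~\cite{BPR}. The prime $p$, the arrangement $\cC$ and the form are found by
explicit search. The conditions on $r_0$ and $r$ are first-order conditions on their
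exponentials, so suitable values can be computed. The proof of Lemma~\ref{lem:rigid} then
gives $N$.

For any $d$ we can list the elements of $\Gamma$ moving $o_0$ by at most $d$, and the lines of
$\cL$ meeting $B_d$. Indeed, both are given by lattice points bounded at all archimedean
places. Increase $d$ until the set of points which are at least as close to $o_0$ as to each
listed translate of $o_0$ lies in $B_{d/2}$. This happens eventually, by cocompactness, and
the set is then a Dirichlet domain. We obtain finitely many semialgebraic charts for
$\B/\Gamma$, for $D$ and for the blow-up. From these we get a triangulation of the blow-up in
which the strict transforms are subcomplexes.

Now search through the finite unramified covers until, on one of them, the complement of
$\widehat D$ has a homomorphism from its first homology to $\Z/p$ sending each meridian to its
weight. This search terminates by the proof of Theorem~\ref{thm:surface}, which applies to the
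branched cover defined by any such homomorphism. We obtain a triangulation of $X$.

Finally, enumerate the smooth projective surfaces over $\overline{\Q}$, triangulate them, and
search for a homotopy equivalence with $X$. Such an equivalence has a finite certificate,
consisting of simplicial maps and homotopies between subdivisions. This search also
terminates: $X$ is a fibre of a smooth projective family over a connected base defined over
$\overline{\Q}$, so it is diffeomorphic to a fibre over an algebraic point.
\end{proof}

Collins and Miller~\cite{CM} show that there is a group $G_0$ with unsolvable word problem
which is obtained from a finitely generated free group by finitely many successive HNN
extensions, with finitely generated free associated subgroups. We use the corresponding finite
presentation, in which the relations of each stable letter match free bases of its two
associated subgroups. For a word $\omega$ in the generators, add a generator $c$ and the
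relator $c\omega c^{-1}\omega^{-1}$. Let $K_\omega$ be the barycentric subdivision of a
triangulation of the resulting presentation complex.

\begin{lemma}\label{lem:words}
If $\omega=1$ in $G_0$, then $K_\omega$ is not aspherical. If $\omega\neq1$, then every
subcomplex of $K_\omega$ containing the $1$-skeleton is aspherical.
\end{lemma}

\begin{proof}
If $\omega=1$, the last cell is attached along a null-homotopic loop, so $K_\omega$ has a
$2$-sphere as a wedge summand. Suppose that $\omega\neq1$. The group $G_0$ is torsion-free, so
the last step is again an HNN extension with free associated subgroups.

Up to homotopy, a subcomplex containing the $1$-skeleton is a wedge of circles and of the
complex of a presentation obtained by omitting some relators. At each stage of the tower, the
group of this smaller presentation maps onto the original group. So the words which match up
in the surviving relations of the next stable letter are still free bases of the subgroups
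they generate. The complex is therefore an iterated graph of aspherical spaces with
$\pi_1$-injective edge spaces, and is aspherical.
\end{proof}

\begin{theorem}\label{thm:main}
Let $n\geq2$. The set of aspherical smooth projective varieties of dimension $n$ over
$\overline{\Q}$ is not recursively enumerable. In particular, no algorithm decides whether a
smooth projective variety of dimension $n$ is aspherical.
\end{theorem}

\begin{proof}
Given $\omega$, apply Lemma~\ref{lem:effective} to $K_\omega$, and take the product of the
resulting surface with $n-2$ elliptic curves defined over $\Q$. By Theorem~\ref{thm:surface}
and Lemma~\ref{lem:words}, this variety is aspherical if and only if $\omega\neq1$ in $G_0$.
An enumeration of the aspherical varieties would therefore enumerate the nontrivial words.
The trivial words can always be enumerated, so the word problem of $G_0$ would be solvable.
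\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCKT} J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick and D.~Toledo,
\emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math.
Soc., 1996.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in real algebraic geometry},
2nd edition, Springer, 2006.

\bibitem{BP} W.~A.~Bogley and S.~J.~Pride, \emph{Aspherical relative presentations}, Proc.
Edinburgh Math. Soc. \textbf{35} (1992), 1--39.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{CM} D.~J.~Collins and C.~F.~Miller III, \emph{The word problem in groups of
cohomological dimension $2$}, in: Groups St Andrews 1997 in Bath, I, London Math. Soc. Lecture
Note Ser. 260, Cambridge Univ. Press, 1999, 211--218.

\bibitem{DAVIS} M.~W.~Davis, \emph{Groups generated by reflections and aspherical manifolds
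not covered by Euclidean space}, Ann. of Math. (2) \textbf{117} (1983), 293--324.

\bibitem{HIRZ} F.~Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in:
Arithmetic and geometry, II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

\bibitem{HW} W.~Hu and P.~Wu, \emph{Projective surfaces with infinite fundamental group and
trivial profinite completion}, arXiv:2611.17847.

\bibitem{KAP} M.~Kapovich, \emph{Dirichlet fundamental domains and topology of projective
varieties}, Invent. Math. \textbf{194} (2013), 631--672.

\bibitem{MILLSON} J.~J.~Millson, \emph{On the first Betti number of a constant negatively
curved manifold}, Ann. of Math. (2) \textbf{104} (1976), 235--247.

\bibitem{MS} G.~D.~Mostow and Y.-T.~Siu, \emph{A compact K\"ahler surface of negative
curvature not covered by the ball}, Ann. of Math. (2) \textbf{112} (1980), 321--360.

\bibitem{PANOV} D.~Panov, \emph{Complex surfaces with CAT(0) metrics}, Geom. Funct. Anal.
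\textbf{21} (2011), 1218--1238.

\bibitem{RANDELL} R.~Randell, \emph{The fundamental group of the complement of a union of
complex hyperplanes}, Invent. Math. \textbf{69} (1982), 103--108; correction, \textbf{80}
(1985), 467--468.

\bibitem{ST} M.~Stover and D.~Toledo, \emph{Residual finiteness for central extensions of
lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties}, arXiv:2108.12404.

\bibitem{ZHENG} F.~Zheng, \emph{Examples of non-positively curved K\"ahler manifolds}, Comm.
Anal. Geom. \textbf{4} (1996), 129--160.

\end{thebibliography}

\end{document}
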